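# Homogenization and the turbulent flame speed for the $G$-equation in the Kraichnan model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $G$-equation of flame propagation in an isotropic, incompressible Gaussian flow that is white in time and has an arbitrary spatial spectrum. We prove almost sure homogenization, and we determine the effective flame speed $s_T$ up to constants that depend only on the dimension. If $s_L$ is the laminar speed and $S$ is the structure function of the flow, then $s_T^{2/3}-s_L^{2/3}$ is comparable to $\int_0^\infty (S(r)/r)^{2/3}\,dr/r$. This holds for every intensity and any number of active scales. It yields the $4/3$-law for weak flows and, for the Kolmogorov–Richardson spectrum, Damköhler's law uniformly in the Reynolds number. For the critical spectrum the speed grows like the power $3/2$ of the logarithm of the scale ratio. We also find the order of the rate at which the flow spreads a passive set.

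## 1. Introduction

This paper concerns the behavior, for small $\varepsilon$, of the stochastic level set equation

$$du^\varepsilon+\langle Du^\varepsilon,\circ\,dW^\varepsilon\rangle=s_L|Du^\varepsilon|\,dt\quad\text{in }\mathbb R^N\times(0,\infty),\qquad u^\varepsilon(\cdot,0)=u_0,\tag{1.1}$$

where $N\ge2$, $s_L>0$ and $W^\varepsilon(x,t)=\varepsilon W(x/\varepsilon,t/\varepsilon)$.

This is the $G$-equation of premixed combustion. The level sets of $u^\varepsilon$ are flame fronts, which are carried by the velocity $\partial_tW$ and advance into the fluid with the laminar speed $s_L$. On large scales the wrinkled front should move with a constant speed $s_T$, the turbulent flame speed. The central question of the subject is how $s_T$ depends on the flow.

For periodic flows, Cardaliaguet, Nolen and Souganidis [CNS] proved that the effective speed exists and characterized when it exceeds $s_L$; see also [XY1]. Existence was extended to steady random flows in [NN, CS], and to bounded flows that decorrelate in time in [BIN, ZZ]. The size of $s_T$ is known for special flows, such as cellular ones; see [XY2] and the survey [XYR]. For flows with many interacting scales there are competing formal predictions [D, Y, P, KA]. We know of no published theorem that determines $s_T$ from the spectrum.

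We prove such a theorem for the Kraichnan ensemble [Kr]. Thus $W$ is a centered Gaussian field with

$$\mathbb E\,W(x,t)\otimes W(y,t')=\min(t,t')\int\cos\langle\zeta,x-y\rangle\Big(I-\frac{\zeta\otimes\zeta}{|\zeta|^2}\Big)F(d\zeta).\tag{1.2}$$

The spectrum $F$ is any nonzero, finite, rotation invariant measure on $\mathbb R^N\setminus\{0\}$ with moments of all orders. The moments only serve to make the flow smooth, and they do not enter the bounds for $s_T$.

To state the results, we set

$$S(r)=\int\min(1,r^2|\zeta|^2)\,F(d\zeta),\qquad \kappa(r)=\frac{S(r)}r,\qquad \Sigma=\int_0^\infty\kappa(r)^{2/3}\,\frac{dr}r<\infty.\tag{1.3}$$

Up to constants, $S(r)$ is the relative diffusivity of two particles at distance $r$, and $\kappa(r)$ is the turnover velocity of the eddies of size $r$. Unless we say otherwise, $c$ and $C$ are positive constants that depend only on $N$, and $A\asymp B$ means $cB\le A\le CB$.

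The first result is that (1.1) homogenizes.

**Theorem 1.1.** *There is a deterministic $s_T\in[s_L,\infty)$ such that, almost surely and for every $u_0\in BUC(\mathbb R^N)$, the $u^\varepsilon$ converge locally uniformly in $\mathbb R^N\times[0,\infty)$, as $\varepsilon\to0$, to the solution of*

$$\bar u_t=s_T|D\bar u|,\qquad \bar u(\cdot,0)=u_0.$$

The main result identifies the speed.

**Theorem 1.2.** *There are $c,C>0$, depending only on $N$, such that, for every spectrum $F$ and every $s_L>0$,*

$$c\,\Sigma\ \le\ s_T^{2/3}-s_L^{2/3}\ \le\ C\,\Sigma.\tag{1.4}$$

*Equivalently, $s_T-s_L\asymp s_L^{1/3}\Sigma+\Sigma^{3/2}$.*

Replacing $W$ by $AW$ multiplies $\Sigma$ by $A^{4/3}$. For small $A$, (1.4) therefore gives the exponent $4/3$ predicted by Kerstein and Ashurst [KA]; see also [MK]. Since $c$ and $C$ do not depend on $F$, the theorem also applies to inertial ranges of arbitrary length.

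**Corollary 1.3.** *Let $\gamma\in(0,2)$, $0<r_-\le r_+/2$ and $F(d\zeta)=S_*|\zeta|^{-N-\gamma}\mathbf 1_{\{1/r_+\le|\zeta|\le1/r_-\}}\,d\zeta$. Then, with constants that depend only on $N$ and $\gamma$,*

$$s_T\asymp s_L+S_*\times\begin{cases}r_+^{\gamma-1}&\text{if }\gamma>1,\\ \big(\log(r_+/r_-)\big)^{3/2}&\text{if }\gamma=1,\\ r_-^{\gamma-1}&\text{if }\gamma<1.\end{cases}$$

The Kolmogorov–Richardson exponent is $\gamma=4/3$. In that case $s_T$ is comparable to $s_L$ plus the turnover velocity of the largest eddies, however small $s_L$ and $r_-$ are. This is Damköhler's law [D], with no bending and no logarithmic correction of the kind proposed in [Y].

The critical case $\gamma=1$ shows how the scales combine. If each octave contributed in proportion to its variance, as in the closure [P], the speed would grow like $\log(r_+/r_-)$. The true growth is faster.

The proof also covers $s_L=0$. Let $\Phi_{0,t}$ be the flow generated by $W$. It is known that it stretches connected sets at a linear rate [CSS1, CSS2, SS], and explicit upper bounds for the rate are given in [Sc]. The last result determines the order of this rate.

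**Theorem 1.4.** *If $K$ is compact and connected, and its volume is large enough in terms of $F$, then, almost surely,*

$$c\,\Sigma^{3/2}\le\liminf_{t\to\infty}\frac{\operatorname{diam}\Phi_{0,t}(K)}t\le\limsup_{t\to\infty}\frac{\operatorname{diam}\Phi_{0,t}(K)}t\le C\,\Sigma^{3/2}.$$

The exponent in (1.4) has a simple origin. Suppose that the eddies smaller than $\ell$ allow an effective speed $s$. A trajectory that uses a lateral speed $w$ loses about $w^2/s$ of its forward speed. In return, once every $\ell/w$ units of time, it can choose between two positions at distance $\ell$, which gains about $(\kappa(\ell)w)^{1/2}$. The best balance increases $s^{2/3}$ by about $\kappa(\ell)^{2/3}$.

The difficulty is to show that these increments add up over arbitrarily many scales, and that no strategy does better. The scales are not separated, and the small eddies are swept by the large ones with a noise much stronger than their own. We do not identify the constants in (1.4), and we do not treat flows with a positive correlation time.

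Several ideas come from earlier work. The one-scale balance is that of [KA]. Multiscale sums of the same type appear in the matching theorem of Leighton and Shor [LS] (see also [T]) and in Liouville first passage percolation [DG]. Switching between two points of a connected set goes back to [CSS1, SS]. The use of volume growth in place of coercivity is from [CNS, BIN], and the variance argument of Section 2 is from [H]. A different Hamilton–Jacobi equation with white-in-time noise is homogenized in [Se].

Theorem 1.1 is proved in Section 2. The lower and upper bounds of Theorem 1.2 are proved in Sections 3 and 4, and Corollary 1.3 and Theorem 1.4 in Section 5. Two elementary lemmas are proved in the Appendix. For the standard facts about stochastic flows we refer to [BH, Ku].

## 2. Homogenization

We first recall the control representation. In the equation $dX=W(X,dt)$ the Itô and Stratonovich integrals agree. The equation generates a flow $\Phi_{t_0,t}$ of smooth, volume preserving diffeomorphisms with independent increments. The law of the flow is invariant under rigid motions, time shifts and time reversal. The local suprema of $|D\Phi_{t_0,t}^{\ }(x)^{-1}|$ have moments of all orders, so, by the Borel–Cantelli lemma, they grow sublinearly in $x$.

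Hence, for every bounded measurable control $\alpha$ and every starting point, the equations

$$X_t=\Phi_{t_0,t}(\xi_t),\qquad \xi'_t=D\Phi_{t_0,t}(\xi_t)^{-1}\alpha_t\tag{2.1}$$

define a unique path. This is the pathwise meaning of $dX=\alpha\,dt+W(X,dt)$. The path depends continuously on the starting point and on $\alpha\in L^1$, and it is the Itô solution when $\alpha$ is an adapted step function.

We call $X$ *admissible* if $|\alpha|\le s_L$. The control may depend on the future of $W$. For a compact set $K$, let $R_{t_0,t}(K)$ be the set of positions at time $t$ of the admissible paths that start in $K$ at time $t_0$. It is compact, and it is connected if $K$ is.

The change of variables $x=\Phi_{0,t}(\xi)$ turns the unscaled equation (1.1) into a Hamilton–Jacobi equation with continuous coefficients. As usual, the solution of (1.1) is defined through the viscosity solution of that equation. Thus

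$$u^\varepsilon(x,t)=\max\{u_0(y):\ x/\varepsilon\in R_{0,t/\varepsilon}(y/\varepsilon)\}.\tag{2.2}$$

Since $S(r)$ is nondecreasing and $S(r)/r^2$ is nonincreasing, we have

$$S(r)\le S(\ell)(1+r^2/\ell^2),\qquad \tfrac12\le\frac{\kappa(2r)}{\kappa(r)}\le2,\qquad \Sigma\asymp\sum_{k\in\mathbb Z}\kappa(2^k)^{2/3}.\tag{2.3}$$

The following lemma is proved in the Appendix.

**Lemma 2.1.** *(i) The covariance matrix $\mathcal S(z)$ of $W(x+z,1)-W(x,1)$ satisfies $cS(|z|)I\le\mathcal S(z)\le CS(|z|)I$.*

*(ii) For every nonempty compact $K$,*
$$|R_{t_0,t}(K)|^{1/N}\ge|K|^{1/N}+|B_1|^{1/N}s_L(t-t_0).$$
*The same bound holds for the sets reached backward in time.*

The next estimate, proved in Section 4, is the key to all the upper bounds. For a function $\alpha$ on $[0,T]$ we write $\bar\alpha$ for its average and $\|\alpha\|^2=T^{-1}\int_0^T|\alpha|^2$.

**Proposition 2.2.** *There are $\vartheta_0,C>0$, depending only on $N$, with the following property. Let $s_L\ge0$, $w\ge\Sigma^{3/2}/\vartheta_0^2$ and $\vartheta=(\Sigma^{3/2}/w)^{1/2}$. There are $T_0,c_*>0$ such that, if $T\ge T_0$ is a power of $2$, then, with probability at least $1-e^{-c_*T}$, every admissible path on $[0,T]$ with $|X_0|\le T^2$ satisfies*

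$$\sup_{t\le T}\Big|X_t-X_0-\int_0^t\alpha\Big|\le C\vartheta\,T\,\big(w+\|\alpha-\bar\alpha\|\big).\tag{2.4}$$

In the rest of this section the constants may depend on $F$ and $s_L$. The proposition gives the following substitute for finite speed of propagation.

**Corollary 2.3.** *If $T$ is a large power of $2$, then, with probability at least $1-e^{-cT}$, every admissible path that is defined on a subinterval of $[0,T]$ and meets $B_{T^2/2}$ has diameter at most $CT$. In particular, for $y\ge C(1+t)$,*

$$\mathbb P\big(R_{0,t}(0)\not\subset B_y\big)\le e^{-cy}.\tag{2.5}$$

**Proof.** Extend the path to $[0,\infty)$ with zero control, and apply Proposition 2.2 with all the times $2^iT$, $i\ge0$. Suppose that $4^{i-1}T^2<|X_0|\le4^iT^2$ for some $i\ge1$. Then, up to time $T$, the path moves by at most $C2^iT\le|X_0|/2$, so it misses $B_{T^2/2}$. Hence $|X_0|\le T^2$ and (2.4) applies. For (2.5), take $T$ comparable to $y$. ∎

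**Proof of Theorem 1.1.** For a unit vector $e$, set

$$m_t=\max\{\langle y,e\rangle:\ y\in R_{0,t}(0)\},\qquad \mu(t)=\mathbb E\,m_t.$$

By isotropy $\mu$ does not depend on $e$. A constant control and (2.5) give $s_Lt\le\mu(t)\le C(1+t)$. Restarting from a maximizer, we find $m_{t+t'}\ge m_t+m'_{t'}$, where $m'$ is a copy of $m$ independent of $m_t$. Hence $\mu$ is superadditive, and we define

$$s_T=\lim_{t\to\infty}\frac{\mu(t)}t=\sup_{t>0}\frac{\mu(t)}t.\tag{2.6}$$

We next estimate the fluctuations. The random variable $\Theta=m_{2t}-m_t-m'_t$ is nonnegative and has mean $\mu(2t)-2\mu(t)$. For $t\ge1$, (2.5) gives $\mathbb E\Theta^2\le Ct\,\mathbb E\Theta+C$. If $v(t)$ is the standard deviation of $m_t/t$, it follows that

$$v(2t)\le\frac{v(t)}{\sqrt2}+C\Big(\frac{\mu(2t)}{2t}-\frac{\mu(t)}t+\frac1{t^2}\Big)^{1/2}.$$

Along the sequence $2^kt$ the squares of the last term are summable, because the differences telescope. Hence $\sum_kv(2^kt)^2<\infty$ for every $t>0$.

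Now let $|a|<s_T$, and choose $\tau$ with $\mu(\tau)>|a|\tau$. The means of the random points of $R_{0,\tau}(0)$, with auxiliary randomness allowed, form a convex set with support function $\mu(\tau)$. One of these points therefore has mean $a\tau$. Concatenating independent copies of it and using Chebyshev's inequality, we get

$$\mathbb P\big(\operatorname{dist}(at,R_{0,t}(0))>\delta t\big)\le C_{a,\delta}/t.$$

Applying these two bounds to finitely many $e$ and $a$, we obtain, for all $t,\delta>0$,

$$\sum_k\mathbb P\Big(d_H\big((2^kt)^{-1}R_{0,2^kt}(0),\ \overline B_{s_T}\big)>\delta\Big)<\infty,\tag{2.7}$$

where $d_H$ is the Hausdorff distance.

Let $\varepsilon=2^{-k}$. By stationarity and time reversal, (2.7) shows that, for each $(x,t)$, the set of points $y$ in (2.2) converges almost surely to $\overline B_{s_Tt}(x)$. By Fubini's theorem, the following then holds almost surely. For every $u_0$, every dyadic rational $t$ and almost every $x$,

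$$u^\varepsilon(x,t)\to\bar u(x,t)=\max_{|y-x|\le s_Tt}u_0(y).\tag{2.8}$$

To make the convergence uniform, fix $\delta=2^{-i}$. Apply Corollary 2.3, with $T=4\delta/\varepsilon$, to the rescaled time intervals $[j\delta,(j+4)\delta]$, $0\le j\le\delta^{-2}$. Almost surely, for large $k$, every rescaled admissible path in one of these intervals that meets $B_{1/\delta}$ has diameter at most $C\delta$.

Let $|x|<1/\delta$ and $t\in[(j+1)\delta,(j+2)\delta]$. Let $A_-$ be the set of points at time $j\delta$ from which $(x,t)$ can be reached, and let $A_+$ be the set reached from $(x,t)$ at time $(j+3)\delta$. Both lie in $B_{C\delta}(x)$, and both have measure at least $|B_{s_L\delta}|$ by Lemma 2.1. Moreover, by (2.2),

$$\sup_{A_-}u^\varepsilon(\cdot,j\delta)\le u^\varepsilon(x,t)\le\inf_{A_+}u^\varepsilon(\cdot,(j+3)\delta).$$

By (2.8), for large $k$ and uniformly in $(x,t)$, each of $A_\pm$ contains a point at which $|u^\varepsilon-\bar u|\le\delta$. For $t\le\delta$, $u^\varepsilon(x,t)$ is a value of $u_0$ in $B_{C\delta}(x)$. Since $\bar u$ is uniformly continuous and $\delta$ is arbitrary, the convergence along $\varepsilon=2^{-k}$ is locally uniform.

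Finally, let $\varepsilon=\lambda2^{-k}$ with $\lambda\in[1,2]$. Then $u^\varepsilon(\lambda x,\lambda t)$ is the solution with parameter $2^{-k}$ and datum $u_0(\lambda\,\cdot)$. These data form a compact family for locally uniform convergence, and Corollary 2.3 bounds the domain of dependence. The convergence is therefore uniform in $\lambda$. ∎

## 3. Enhancement of the speed

We prove the lower bound in (1.4) by constructing steering rules one scale at a time. Throughout the section we allow $s_L=0$.

Fix $\ell^*>0$, and let $\mathcal K$ be the family of compact connected sets of measure at least $|B_{\ell^*}|$. By Lemma 2.1, $K\in\mathcal K$ implies $R_{t_0,t}(K)\in\mathcal K$. Moreover, if $x\in K\in\mathcal K$ and $\ell\le\ell^*$, then $K$ contains a point at distance exactly $\ell$ from $x$.

We say that $(\tau,s,\delta)$ is *attainable* if there is a measurable rule of the following kind. Its inputs are a set $K\in\mathcal K$, a point $x\in K$, a vector $a$ with $|a|\le s$, the field $W$ on $[0,\tau]$, and an independent uniform random variable. It returns a point $X\in R_{0,\tau}(K)$ such that

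$$\mathbb EX=x+\tau a\qquad\text{and}\qquad\mathbb E|X-Y_\tau|^2\le\delta\tau,\tag{3.1}$$

where $dY=a\,dt+W(Y,dt)$ and $Y_0=x$. Comparing $X$ with $Y$ removes the sweeping by the large eddies. The choice $X=Y_\tau$ shows that $(\tau,s_L,0)$ is attainable for every $\tau$.

A rule can be iterated. Let $a(t)$ be deterministic and constant on each $[j\tau,(j+1)\tau)$, with $|a|\le s$. At time $j\tau$, apply the rule to the set $R_{0,j\tau}(K)$, the point returned at the previous step and the vector $a(j\tau)$, with a new uniform variable.

Let $Z$ follow $dZ=a\,dt+W(Z,dt)$ during each step, and jump at the end of the step to the point returned by the rule. Then $Z_{j\tau}\in R_{0,j\tau}(K)$. The process $Z$ is adapted to the filtration $\mathcal F_t$ generated by $W$ and the uniform variables already used, and

$$Z_t=x+\int_0^ta+\int_0^tW(Z_r,dr)+Q_t.\tag{3.2}$$

Here $Q$ is constant between the times $j\tau$, and $(Q_{j\tau})_j$ is a martingale whose increments have second moments at most $\delta\tau$.

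The main step is the following lemma, which we prove at the end of the section.

**Lemma 3.1.** *There are $\varepsilon_0,c_0\in(0,1)$ and $C_0$, depending only on $N$, with the following property. Let $(\tau,s,\delta)$ be attainable, let $\ell\le\ell^*$ and $\kappa=\kappa(\ell)$, and assume that*

$$\delta\le\varepsilon_0S(\ell)\qquad\text{and}\qquad\tau\le\frac{\varepsilon_0\,\ell}{\kappa+\kappa^{1/3}s^{2/3}}.\tag{3.3}$$

*Then $(T,s',C_0S(\ell))$ is attainable, where*

$$s'^{\,2/3}=s^{2/3}+c_0\kappa^{2/3}\qquad\text{and}\qquad T\le\frac{C_0\,\ell}{\kappa+\kappa^{1/3}s^{2/3}}.$$

Applying it along a suitable sequence of scales gives the next result.

**Proposition 3.2.** *For some $\ell^*$ there is an attainable triple $(T,s,\delta)$ with $s^{2/3}\ge s_L^{2/3}+c\Sigma$.*

**Proof.** Write $\kappa_j=\kappa(2^j)$, and call $j$ dominant if $\kappa_i\le2^{|i-j|/4}\kappa_j$ for all $i$. Given $i$, any maximizer $j$ of $\kappa_j2^{-|i-j|/4}$ is dominant and satisfies $\kappa_i\le2^{-|i-j|/4}\kappa_j$. By (2.3), the sum of $\kappa_j^{2/3}$ over the dominant $j$ is therefore at least $c\Sigma$.

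Fix $m=m(N)$ with $2C_02^{-3m/4}\le\varepsilon_0$. There is a finite set of dominant indices, all congruent modulo $m$, over which the sum is still at least $c\Sigma$. Let $\ell^*$ be the largest of the corresponding scales $2^j$. We apply Lemma 3.1 at these scales in increasing order, starting from $(\tau,s_L,0)$ with $\tau$ small.

It remains to check (3.3) at each stage. Let $\ell<\ell'=q\ell$ be consecutive scales, so that $q\ge2^m$, and write $\kappa'=\kappa(\ell')$. Both scales are dominant, so $q^{-1/4}\le\kappa'/\kappa\le q^{1/4}$. Hence

$$C_0S(\ell)\le C_0q^{-3/4}S(\ell')\qquad\text{and}\qquad\kappa'+\kappa'^{\,1/3}s'^{\,2/3}\le2q^{1/4}\big(\kappa+\kappa^{1/3}s^{2/3}\big).$$

By the choice of $m$, these inequalities give (3.3) at the scale $\ell'$. ∎

**Proof of the lower bound in Theorem 1.2.** Take $\ell^*$ and $(T,s,\delta)$ from Proposition 3.2, and set $t_0=\ell^*/s_L$. By Lemma 2.1, $R_{0,t_0}(0)\in\mathcal K$. Starting at time $t_0$ from this set and from the point $\Phi_{0,t_0}(0)$, which has mean zero, we iterate the rule with $a=se$. By (3.2), $\mu(t_0+jT)\ge jTs$. Then (2.6) gives $s_T\ge s$. ∎

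**Proof of Lemma 3.1.** We run two copies of the given rule, at distance of order $\ell$ from each other, and select one of them at the end. Let $\theta,\eta\in(0,1)$ be constants that will be fixed below. There are two cases.

* *Steering case:* $\kappa\le\theta^2\eta(\kappa s^2)^{1/3}$. We set $w=\eta(\kappa s^2)^{1/3}$. Then $\kappa\le\theta^2w$, and hence $w\le s$. We set $s_0=(s^2-w^2)^{1/2}$.
* *Switching case:* the opposite inequality holds. We set $w=\kappa$ and $s_0=s$.

In both cases

$$c(\kappa+\kappa^{1/3}s^{2/3})\le w\le\kappa+\kappa^{1/3}s^{2/3}.\tag{3.4}$$

If $\varepsilon_0\le1/8$, then by (3.3) there is a multiple $T$ of $4\tau$ in $[\ell/(2w),\ell/w]$. Set $\sigma=(S(\ell)T)^{1/2}$. Then $\sigma/T\ge(\kappa w)^{1/2}$. Moreover, $\sigma\le\theta\ell$ in the steering case, and $\ell/\sqrt2\le\sigma\le\ell$ in the switching case.

Given $(K,x,a)$, let $a_0$ be the projection of $a$ onto $\overline B_{s_0}$. Let $Z^1$ be the process (3.2) started from $x$ with the constant vector $a_0$. We define a second process $Z^2$ of the form (3.2) as follows.

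* In the steering case it starts from $x$. Fix a unit vector $e^\perp$ orthogonal to $a$. The process uses $a_0+we^\perp$ on $[0,T/4)$, then $a_0$ on $[T/4,3T/4)$, and then $a_0-we^\perp$ on $[3T/4,T)$. All three vectors have length at most $s$.
* In the switching case it uses $a_0$, and starts from the lexicographically smallest point of $K\cap\partial B_\ell(x)$.

Both $Z^1_T$ and $Z^2_T$ lie in $R_{0,T}(K)$. Their difference is given by

$$\Delta_t=Z^2_t-Z^1_t=\rho(t)+M_t+Q_t,\qquad M_t=\int_0^t\big[W(Z^2_r,dr)-W(Z^1_r,dr)\big].$$

Here $\rho$ is deterministic, $|\rho|\le\ell$, and $Q$ is the difference of the two jump processes. By Doob's inequality and (3.3),

$$\mathbb E\sup_{t\le T}|Q_t|^2\le16\,\varepsilon_0\sigma^2.\tag{3.5}$$

The quadratic variation of $M$ has density $\mathcal S(\Delta_t)$. Lemma 2.1 and (2.3) therefore give

$$\mathbb E|M_t|^2\le CS(\ell)\int_0^t\big(1+\ell^{-2}\,\mathbb E|M_r|^2\big)\,dr.$$

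Since $S(\ell)T\le\ell^2$, Gronwall's lemma yields

$$\mathbb E|M_t|^2\le C_1\sigma^2\qquad(t\le T),\tag{3.6}$$

with $C_1=C_1(N)$.

We claim that there is $c_1\in(0,1)$, independent of $\eta$, such that

$$\mathbb E\langle\Delta_T,e\rangle_+\ge c_1\sigma\qquad\text{for every unit vector }e.\tag{3.7}$$

The proof uses the following form of the support theorem. Let $t_1<t_2\le T$, and let $\mathcal A\in\mathcal F_{t_1}$ have probability at least $1/2$. Let $\psi$ be a deterministic path with $\psi(t_1)=0$ and $|\psi'|\le C\sigma/T$, and set $y=M-M_{t_1}-\psi$. Suppose that, on $\mathcal A$ and for $t\in[t_1,t_2]$, the inequalities

$$|y_t|\le\sigma/8,\qquad|Q_t|\le\sigma/8\tag{3.8}$$

imply $\ell/16\le|\Delta_t|\le2\ell$. Then, if $\varepsilon_0$ is small, with probability at least $c$ the event $\mathcal A$ occurs and (3.8) holds on all of $[t_1,t_2]$.

To see this, set $r=\sigma/8$ and $p=r^2-|y|^2$. While (3.8) holds, the eigenvalues of $\mathcal S(\Delta_t)$ are comparable to $r^2/T$. By Itô's formula, the drift of $e^{A(t-t_1)/T}p^2$ is then at least

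$$T^{-1}e^{A(t-t_1)/T}\big(Ap^2-Cr^2p+cr^2(r^2-p)\big),$$

which is nonnegative for a large constant $A$.

Stop this process at $t_2$, or earlier if $|y|$ reaches $r$ or $|Q|$ exceeds $r$. It starts at $r^4$, is at most $e^Ar^4$, and vanishes when $|y|=r$. Hence, with probability at least $e^{-A}/2$, the event $\mathcal A$ occurs and $|y|<r$ up to the stopping time. By (3.5), $|Q|$ exceeds $r$ with probability at most $C\varepsilon_0$. This proves the assertion.

In the switching case, take $t_1=0$ and $t_2=T$, and let $\mathcal A$ be the whole space. Choose $\psi$ so that $\rho+\psi$ moves along $\partial B_\ell$ from $\rho$ to $\ell e$. On the event above, $\langle\Delta_T,e\rangle\ge\ell-\sigma/4\ge3\sigma/4$, and (3.7) follows.

In the steering case, take $t_1=T/4$, $t_2=3T/4$, $A_1=(2C_1)^{1/2}$ and $\mathcal A=\{|M_{t_1}|\le A_1\sigma\}$. Let $\psi$ be linear with $\psi(t_2)=(A_1+1)\sigma e$. On $[t_1,t_2]$ we have $\ell/8\le|\rho|\le\ell/4$, while (3.8) gives $|\Delta-\rho|\le(2A_1+2)\sigma$. We fix $\theta$ so that $(2A_1+2)\theta\le1/16$. The assertion then applies, and

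$$\langle M_{t_2}+Q_{t_2},e\rangle\ge3\sigma/4$$

with probability at least $c$. Since $M+Q$ is a martingale along the times $j\tau$ and $\rho(T)=0$, Jensen's inequality gives (3.7).

We now make the selection. Assume that $|a|\le s_0+\frac{c_1}2(\kappa w)^{1/2}$, and set $b=(a-a_0)T$, so that $|b|\le c_1\sigma/2$. By (3.7), the function

$$\lambda\mapsto\mathbb E\log\big(1+e^{\langle\lambda,\Delta_T\rangle}\big)-\langle\lambda,b\rangle$$

is strictly convex and is at least $c_1\sigma|\lambda|/2$. Its unique minimizer $\lambda$ depends measurably on $(K,x,a)$. It satisfies $\mathbb E[\pi\Delta_T]=b$, where $\pi=(1+e^{-\langle\lambda,\Delta_T\rangle})^{-1}$.

The new rule returns $X=Z^2_T$ with conditional probability $\pi$, and $X=Z^1_T$ otherwise. Then

$$\mathbb EX=x+a_0T+b=x+aT.$$

To check the second condition in (3.1), note that $|\rho(T)|\le\sqrt2\,\sigma$. Hence (3.5) and (3.6) give $\mathbb E|\Delta_T|^2\le C\sigma^2$. The argument for (3.6), applied to $Z^1-Y$ with deterministic part $(a_0-a)t$, gives $\mathbb E|Z^1_T-Y_T|^2\le C\sigma^2$. Therefore $\mathbb E|X-Y_T|^2\le C_0S(\ell)T$.

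It remains to compute the new speed. In the steering case,

$$s-s_0\le w^2/s=\eta^{3/2}(\kappa w)^{1/2},$$

and we fix $\eta$ by $\eta^{3/2}=c_1/4$. In both cases, by (3.4), the new rule accepts all $a$ with

$$|a|\le s+\tfrac{c_1}4(\kappa w)^{1/2},\qquad\text{where }(\kappa w)^{1/2}\ge c\,(\kappa+\kappa^{2/3}s^{1/3}).$$

This bound is at least $(s^{2/3}+c_0\kappa^{2/3})^{3/2}$ if $c_0$ is small. The bound on $T$ also follows from (3.4). ∎

## 4. The upper bound

We first deduce the upper bound from Proposition 2.2.

**Proof of the upper bound in Theorem 1.2.** If $|\alpha|\le s_L$ and $\beta=\|\alpha-\bar\alpha\|$, then $|\bar\alpha|^2+\beta^2\le s_L^2$. Hence $|\bar\alpha|\le s_L-\beta^2/(2s_L)$. On the event of Proposition 2.2,

$$\frac{m_T}T\le\sup_{\beta\ge0}\Big(s_L-\frac{\beta^2}{2s_L}+C\vartheta(w+\beta)\Big)\le s_L+C\Sigma^{3/4}w^{1/2}+\frac{Cs_L\Sigma^{3/2}}w.$$

By (2.5), the complement of this event contributes $o(T)$ to $\mu(T)$. Choosing $w=\Sigma^{3/2}/\vartheta_0^2+s_L^{2/3}\Sigma^{1/2}$, we obtain

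$$s_T\le s_L+C\big(s_L^{1/3}\Sigma+\Sigma^{3/2}\big),$$

which is equivalent to the upper bound in (1.4). ∎

The rest of the section is devoted to Proposition 2.2. Since the controls anticipate the noise, stochastic calculus does not apply to them directly. We shadow an admissible path, at coarser and coarser scales, by solutions with deterministic drivers taken from countable families. The difference between two consecutive scales is then a martingale, and the union bound over the drivers is paid for by the oscillation of the control.

For $k\in\mathbb Z$, set

$$\ell_k=2^k,\qquad S_k=S(\ell_k),\qquad\kappa_k=\kappa(\ell_k),\qquad w_k=w\,\kappa_k^{1/3}\,\Sigma^{-1/2}.$$

By (2.3),

$$\sum_k\frac{\kappa_k}{w_k}\le C\vartheta^2\qquad\text{and}\qquad\sum_k(\kappa_kw_k)^{1/2}\le C\vartheta w.\tag{4.1}$$

Let $\tau_k$ be the power of $2$ in $(\ell_k/(2w_k),\ell_k/w_k]$. Again by (2.3), $\tau_k$ is nondecreasing, and $\tau_k/\tau_j\ge2^{2(k-j)/3-1}$ for $j\le k$. Fix $n$ with $S_n\ge F(\mathbb R^N)/2$, and let $T\ge\tau_n$ be a power of $2$.

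For a dyadic interval $I=[t,t']\subset[0,T]$ and $g\in H^1([0,T];\mathbb R^N)$, let

$$c_I(g)=g\big(\tfrac{t+t'}2\big)-\tfrac12\big(g(t)+g(t')\big)$$

be the Schauder coefficient of $g$. Recall that $g$ is determined by $g(0)$, $g(T)$ and the $c_I(g)$, and that $\sum_I4|c_I(g)|^2/|I|=T\|g'-\overline{g'}\|^2$.

If $|I|/\tau_k=2^{\pm j}$ with $j\ge0$, set $q_k(I)=2^{-\lfloor j/4\rfloor}$. Define

$$[g]_k^2=\frac1T\sum_Iq_k(I)\frac{|c_I(g)|^2}{|I|},\qquad H_k(g)=\frac{T\tau_k}{\ell_k^2}\,[g]_k^2.$$

Each $[\,\cdot\,]_k$ is a seminorm. Since $\sum_kq_k(I)\le C$, we have

$$\sum_k[g]_k^2\le C\,\|g'-\overline{g'}\|^2.\tag{4.2}$$

Let $\Psi_k$ be the set of functions $\varphi$ such that $\varphi(0)$ and $\varphi(T)$ lie in $\ell_k\mathbb Z^N\cap\overline B_{2T^2}$, each $c_I(\varphi)$ lies in $\ell_kq_k(I)\mathbb Z^N$, and only finitely many $c_I(\varphi)$ are nonzero. The next lemma is proved in the Appendix.

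**Lemma 4.1.** *(i) If $g\in H^1$ and $|g(0)|,|g(T)|\le2T^2$, there is $\varphi\in\Psi_k$ with $\sup|\varphi-g|\le C_2\ell_k$ and $H_k(\varphi)\le H_k(g)$, where $C_2=C_2(N)$.*

*(ii) If $T$ is large, then $\sum_{\varphi\in\Psi_k}e^{-H_k(\varphi)}\le e^{CT/\tau_k}$ for all $k\le n$.*

A *code of level $k$* consists of three objects:

* a function $\varphi\in\Psi_k$;
* a finite forest of dyadic intervals, whose roots are the $T/\tau_k$ intervals of length $\tau_k$, and in which each node is either a leaf or is split into its two halves;
* a right continuous function $J:[0,T]\to\ell_k\mathbb Z^N$ with $J(0)=0$, which jumps only where two leaves meet, and by at most $(1+\sqrt N)\ell_k$.

The *driver* of the code is $f=\varphi+J$. Its *length* is $L=H_k(\varphi)+\nu$, where $\nu\ge T/\tau_k$ is the number of nodes. For a given $\varphi$ there are at most $C^\nu$ codes with $\nu$ nodes.

We write $Z[f]$ for the Itô solution of

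$$Z_t=f(t)+\int_0^tW(Z_r,dr).$$

There are countably many drivers, so all these solutions are defined on one event of full probability. Between the jumps of $f$ they are given by (2.1).

Consider a code of level $k-1$ with driver $\tilde f$, a code of level $k$ with driver $\varphi+J$, and a node $I=[t,t']$ of the latter. Let $Z^I=Z[\varphi+J(\cdot\wedge t)]$ be the solution obtained by omitting the jumps after time $t$. For $r\in I$, set

$$M^I_r=\int_t^r\big[W(Z[\tilde f]_v,dv)-W(Z^I_v,dv)\big].$$

Let $C_3=C_2+1+\sqrt N$, and let $\zeta_I$ be the first time in $I$ at which $|Z[\tilde f]-Z^I|>2C_3\ell_k$, with $\zeta_I=t'$ if there is none. Define

$$\Xi_I=\frac1{S_k|I|}\ \sup_{t\le r\le\zeta_I}|M^I_r|^2.$$

**Lemma 4.2.** *If $T$ is large, the following two statements hold with probability at least $1-Ce^{-T/\tau_n}$.*

*(i) Let $k\le n$, and consider any two codes of levels $k-1$ and $k$, with lengths $\tilde L$ and $L$. For every family $\mathcal I$ of nodes of the second code with disjoint interiors,*
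$$\sum_{I\in\mathcal I}\Xi_I\le C(L+\tilde L).$$

*(ii) For every code of level $n$, with driver $f$ and length $L$, we have $\sup|Z[f]-f|^2\le CS_nTL$.*

**Proof.** By Lemma 2.1 and (2.3), up to time $\zeta_I$ the quadratic variation of $M^I$ has density at most $CS_k$. The exponential martingale inequality gives $\mathbb E[e^{c\,\Xi_I}\mid\mathcal F_t]\le2$.

Conditioning successively on the left endpoints of the intervals in $\mathcal I$, we obtain, for fixed codes, a fixed family and $A\ge1$,

$$\mathbb P\Big(c\sum_{I\in\mathcal I}\Xi_I>A(L+\tilde L)\Big)\le2^\nu e^{-A(L+\tilde L)}.$$

There are at most $2^\nu$ families. By Lemma 4.1, if $A=A(N)$ is large,

$$\sum_{\text{codes of level }k}4^\nu e^{-AL}\le e^{CT/\tau_k}\sum_{\nu\ge T/\tau_k}(4C)^\nu e^{-A\nu}\le e^{-T/\tau_k}.$$

Summing over the codes of both levels, and then over $k\le n$, gives (i).

The proof of (ii) is the same, since the quadratic variation of the martingale $Z[f]-f$ has density at most $F(\mathbb R^N)I\le2S_nI$. ∎

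**Proof of Proposition 2.2.** We work on the event of Lemma 4.2. By continuity, it is enough to prove (2.4) when $\alpha$ is a step function on dyadic intervals, and both $X_0$ and the values of $\alpha$ have dyadic rational coordinates.

Then $f(t)=X_0+\int_0^t\alpha$ belongs to $\Psi_{k_0}$ for some $k_0<n$, and $X=Z[f]$. We regard $f$ as the driver of a code of level $k_0$, in which all the roots are leaves and $J=0$. We set $f_{k_0}=g_{k_0}=f$.

For $k=k_0+1,\dots,n$ we construct a code of level $k$, with driver $f_k$ and length $L_k$, and a function $g_k\in H^1$. Writing $Z_k=Z[f_k]$, we will have

$$\sup|f_k-g_k|\le C_3\ell_k\qquad\text{and}\qquad\sup|Z_k-Z_{k-1}|\le2C_3\ell_k.\tag{4.3}$$

Suppose that level $k-1$ has been constructed and that $|g_{k-1}(0)|,|g_{k-1}(T)|\le2T^2$. The last condition is checked below. Let $\varphi$ be the approximation of $g_{k-1}$ given by Lemma 4.1. We build the forest and $J$ from left to right, keeping track of the continuous function

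$$M=(Z_{k-1}-f_{k-1})-(Z_k-f_k),\qquad M_0=0.$$

We examine the roots in order. When a node $I=[t,t']$ is examined, $M$ is already known on $[0,t]$, and we let $J(t)$ be a point of $\ell_k\mathbb Z^N$ nearest to $M_t$. If $\sup_I|M^I|\le\ell_k$, then $I$ is a leaf, and $M=M_t+M^I$ on $I$. Otherwise we split $I$, and examine its left half and then its right half. With this rule the jumps of $J$ are at most $(1+\sqrt N)\ell_k$.

On an examined node,

$$Z_{k-1}-Z^I=(f_{k-1}-g_{k-1})+(g_{k-1}-\varphi)+(M_t-J(t))+M^I.$$

Hence

$$|Z_{k-1}-Z^I|\le\tfrac32C_3\ell_k\qquad\text{as long as }|M^I|\le\ell_k.\tag{4.4}$$

In particular, the paths $Z^I$ start in a fixed compact set. They solve (2.1) on $I$ with the bounded control $\varphi'$, so they are equicontinuous. Therefore all sufficiently short nodes are leaves, and the construction ends after finitely many steps.

Let $h_k$ be the function that is affine on each leaf and equals $M$ at the endpoints of the leaves. Set $g_k=g_{k-1}+h_k$. Since $|J-h_k|\le(1+\sqrt N)\ell_k$, the first inequality in (4.3) holds. The second follows from (4.4).

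We now estimate $h_k$ and $L_k$. By (4.4), the stopping time $\zeta_I$ has no effect on a leaf. Lemma 4.2, applied to the family of leaves, gives

$$\|h_k'\|^2\le\frac{S_k}T\sum_{I\text{ leaf}}\Xi_I\le\frac{CS_k}T(L_k+L_{k-1}).\tag{4.5}$$

Call a split node minimal if both its halves are leaves. The minimal nodes have disjoint interiors, and every split node contains one. A minimal node $I$ is contained in $1+\log_2(\tau_k/|I|)\le\tau_k/|I|$ split nodes.

By (4.4), on a split node $|M^I|$ reaches $\ell_k$ no later than $\zeta_I$. Thus $\Xi_I\ge\ell_k^2/(S_k|I|)$. Moreover $S_k\tau_k/\ell_k^2\le\kappa_k/w_k\le C\vartheta^2$. The number of nodes therefore satisfies

$$\nu_k\le\frac T{\tau_k}+2\sum_{I\text{ minimal}}\frac{\tau_k}{|I|}\le\frac T{\tau_k}+C\vartheta^2\sum_{I\text{ minimal}}\Xi_I\le\frac T{\tau_k}+C\vartheta^2(L_k+L_{k-1}).\tag{4.6}$$

Set $\lambda_k=(S_kL_k/T)^{1/2}$, and note that

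$$\frac{S_kH_k(\varphi)}T\le\frac{\kappa_k}{w_k}[g_{k-1}]_k^2,\qquad\frac{S_k}{\tau_k}\le2\kappa_kw_k,\qquad S_k\le4S_{k-1}.$$

If $\vartheta_0$ is small, (4.5) and (4.6) give

$$\|h'_k\|\le C(\lambda_k+\lambda_{k-1}),\qquad\lambda_k\le C(\kappa_kw_k)^{1/2}+C\Big(\frac{\kappa_k}{w_k}\Big)^{1/2}[g_{k-1}]_k+\frac12\lambda_{k-1}.\tag{4.7}$$

The second inequality also holds for $k=k_0$, with the conventions $g_{k_0-1}=f$ and $\lambda_{k_0-1}=0$.

Suppose that the levels up to $m$ have been constructed. Let $\Lambda_m=\sum_{k=k_0}^m\lambda_k$ and $\beta=\|\alpha-\bar\alpha\|$. Since $g_{k-1}=f+\sum_{j<k}h_j$, Minkowski's inequality and (4.2) yield

$$\Big(\sum_{k=k_0}^m[g_{k-1}]_k^2\Big)^{1/2}\le C\Big(\beta+\sum_{j<m}\|h_j'\|\Big)\le C(\beta+\Lambda_m).$$

Summing (4.7), and using the Cauchy–Schwarz inequality and (4.1), we find $\Lambda_m\le C\vartheta(w+\beta+\Lambda_m)$. For small $\vartheta_0$ it follows that

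$$\Lambda_m\le C\vartheta(w+\beta)\qquad\text{and}\qquad\sup|g_m-f|\le CT\Lambda_m.\tag{4.8}$$

In particular, $g_m(0)=X_0$ and $|g_m(T)|\le T^2+CT(w+s_L)\le2T^2$ for $T\ge T_0$. The construction therefore continues up to level $n$.

Finally, write

$$X-f=(X-Z_n)+(Z_n-f_n)+(f_n-g_n)+(g_n-f).$$

By (4.3), the first and third terms are bounded by $C\ell_n$. By Lemma 4.2(ii), the second is bounded by $CT\lambda_n$. Together with (4.8), this gives

$$\sup|X-f|\le C\ell_n+C\vartheta T(w+\beta).$$

Since $\ell_n\le\vartheta wT$ for $T\ge T_0$, the estimate (2.4) follows. ∎

## 5. Power law spectra and passive sets

**Proof of Corollary 1.3.** A direct computation shows that, with constants depending on $N$ and $\gamma$,

$$\kappa(r)\asymp S_*\times\begin{cases}r\,r_-^{\gamma-2}&\text{if }r\le r_-,\\ r^{\gamma-1}&\text{if }r_-\le r\le r_+,\\ r_+^\gamma/r&\text{if }r\ge r_+.\end{cases}$$

Hence $\Sigma$ is comparable to $(S_*r_+^{\gamma-1})^{2/3}$ if $\gamma>1$, to $S_*^{2/3}\log(r_+/r_-)$ if $\gamma=1$, and to $(S_*r_-^{\gamma-1})^{2/3}$ if $\gamma<1$. By Theorem 1.2, $s_T\asymp s_L+\Sigma^{3/2}$. ∎

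**Proof of Theorem 1.4.** When $s_L=0$ we have $R_{0,t}(K)=\Phi_{0,t}(K)$. The upper bound follows from Proposition 2.2, with $w=\Sigma^{3/2}/\vartheta_0^2$, and the Borel–Cantelli lemma along the powers of $2$.

For the lower bound, take $\ell^*$ and $(T,s,\delta)$ from Proposition 3.2, so that $s\ge c\Sigma^{3/2}$, and assume that $|K|\ge|B_{\ell^*}|$. Iterate the rule with $a=se$. By (3.2) and the law of large numbers for martingales, $Z_{jT}/(jT)\to se$ almost surely.

For $t\in[jT,(j+1)T]$, the point $\Phi_{jT,t}(Z_{jT})$ belongs to $\Phi_{0,t}(K)$. It moves as a Brownian motion, so almost surely it stays within $o(j)$ of $Z_{jT}$. The trajectory of a fixed point of $K$ is also a Brownian motion, and hence is $o(t)$. The lower limit is therefore at least $s$. ∎

## 6. Appendix

**Proof of Lemma 2.1.** (i) For unit vectors $e,e'$ and $\rho\ge0$, let $q(\rho,e,e')$ be the average over $\omega\in\partial B_1$ of

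$$\big(1-\cos(\rho\langle\omega,e'\rangle)\big)\big(1-\langle\omega,e\rangle^2\big).$$

By (1.2) and rotation invariance,

$$\langle\mathcal S(z)e,e\rangle=2\int q\big(|\zeta||z|,\,e,\,z/|z|\big)\,F(d\zeta).$$

Since $N\ge2$, the function $q$ is continuous and positive for $\rho>0$. As $\rho\to0$, $q/\rho^2$ converges, uniformly in $(e,e')$, to a positive continuous function. As $\rho\to\infty$, $q\to1-1/N$ uniformly, by the Riemann–Lebesgue lemma. Hence $q\asymp\min(1,\rho^2)$, which proves (i).

(ii) Write $R_t=R_{t_0,t}(K)$. For $y\in R_t$, the path $r\mapsto\Phi_{t,r}(y+(r-t)v)$ has control $D\Phi_{t,r}\,v$. As $h\to0$, $D\Phi_{t,t+h}\to I$, uniformly on compact sets of space and time. Therefore

$$R_{t+h}\supset\Phi_{t,t+h}\big(R_t+\overline B_{s_Lh(1-o(1))}\big).$$

The flow preserves volume, so the Brunn–Minkowski inequality gives

$$|R_{t+h}|^{1/N}\ge|R_t|^{1/N}+|B_1|^{1/N}s_Lh\,(1-o(1)).$$

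Summing over a partition and letting its mesh tend to zero proves the claim. The same argument applies to the inverse flow. ∎

**Proof of Lemma 4.1.** (i) Round every coordinate of $g(0)$, $g(T)$ and $c_I(g)$ toward zero, to the lattices in the definition of $\Psi_k$. This does not increase $H_k$.

Only finitely many coefficients survive, because $|c_I(g)|\le|I|^{1/2}\|g'\|_{L^2(0,T)}$, while $q_k(I)$ is of order $|I|^{1/4}$ for short $I$. In each dyadic generation the Schauder functions have disjoint supports. The error is therefore at most

$$\sqrt N\,\ell_k\Big(1+2\sum_{j\ge0}2^{-\lfloor j/4\rfloor}\Big).$$

(ii) Write $c_I(\varphi)=\ell_kq_k(I)z_I$ with $z_I\in\mathbb Z^N$. Then

$$H_k(\varphi)=\sum_Ip_I|z_I|^2,\qquad p_I=q_k(I)^3\,\tau_k/|I|.$$

For $j\ge0$ there are $2^jT/\tau_k$ intervals of length $2^{-j}\tau_k$. For them $p_I\ge2^{j/4}$, and

$$\log\sum_{z\in\mathbb Z^N}e^{-p_I|z|^2}\le Ce^{-2^{j/4}}.$$

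There are at most $2^{-j}T/\tau_k$ intervals of length $2^j\tau_k$. For them $p_I\ge2^{-7j/4}$, and the same logarithm is at most $C(1+j)$. Summing over $j$, we see that the coefficients contribute a factor of at most $e^{CT/\tau_k}$.

The endpoints can be chosen in at most $(1+CT^2/\ell_k)^{2N}$ ways. Since $1/\tau_k\ge2^{2(n-k)/3-1}/\tau_n$, this number is at most $e^{T/\tau_k}$ for all $k\le n$ once $T$ is large. ∎
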